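# Locally sparse counterexamples to the Galvin–Rödl conjecture, with linear bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Carbonero, Hompe, Moore and Spirkl constructed $K_4$-free graphs of arbitrarily large chromatic number whose triangle-free induced subgraphs have bounded chromatic number. We improve both known generalisations of their theorem.

For every $r$ we construct graphs of clique number $r$ and arbitrarily large chromatic number in which every $K_r$-free induced subgraph $H$ satisfies $\chi(H)\le\max\{2\omega(H)+1,6\}$. The best previous bound was cubic. Our graphs also have no diamonds and no short holes.

For every graph $F$ containing a cycle, we construct graphs of arbitrarily large chromatic number, with the same clique number and girth as $F$, whose $F$-free induced subgraphs are $(2\chi(F)+1)$-colourable. This proves a conjecture of Girão et al. Both bounds are optimal up to a factor of $2+o(1)$.

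As a consequence, $\chi$-bounded classes of $C_4$-free graphs need not be polynomially $\chi$-bounded.

## 1. Introduction

Graphs are finite and simple unless stated otherwise. A graph is *$F$-free* if it has no induced subgraph isomorphic to $F$. A *hole* is an induced cycle of length at least 4, and the *diamond* is $K_4$ minus an edge. We write $[n]=\{1,\dots,n\}$.

### Previous results

Galvin and Rödl, and independently Esperet, conjectured that every graph of bounded clique number and huge chromatic number has a triangle-free induced subgraph of large chromatic number. Carbonero, Hompe, Moore and Spirkl [2] disproved this. They found $K_4$-free graphs of arbitrarily large chromatic number whose triangle-free induced subgraphs are 4-colourable. The two strongest extensions of their theorem that I know of are the following.

* **Briański, Davies and Walczak [1].** For all $n\ge r\ge2$ there is a graph with clique number $r$ and chromatic number $n$ whose induced subgraphs of clique number $m<r$ are $\binom{3m+1}{3}$-colourable. For prime $r$ the bound is $\binom{m+2}{3}$. They remark that improving this last bound "would require an entirely new construction".

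* **Girão, Illingworth, Powierski, Savery, Scott, Tamitegama and Tan [5].** For every graph $F$ with an edge, there are graphs of arbitrarily large chromatic number and clique number $\omega(F)$ whose $F$-free induced subgraphs are $c_F$-colourable, where $c_F=O(|V(F)|^9)$. They prove an analogue that preserves the odd girth of $F$, and they conjecture that the girth of $F$ can be preserved.

### New results

**Theorem 1.** For all integers $n\ge r\ge2$ and $g\ge3$, there is a graph $G$ with $\chi(G)=n$ and $\omega(G)=r$ such that:

1. every induced subgraph $H$ with $\omega(H)<r$ satisfies $\chi(H)\le\max\{2\omega(H)+1,\,6\}$;
2. the vertex set of every cycle of length at most $g$ is a clique.

The table compares the bounds on $\chi(H)$.

| $\omega(H)$ | 2 | 3 | 4 | 5 | $m\ge3$ |
|---|---|---|---|---|---|
| [1], all $r$ | 35 | 120 | 286 | 560 | $\binom{3m+1}{3}$ |
| [1], prime $r$ | 4 | 10 | 20 | 35 | $\binom{m+2}{3}$ |
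| Theorem 1, all $r$ | 6 | 7 | 9 | 11 | $2m+1$ |

Taking $H=K_m$ shows that no bound below $m$ is possible.

Part 2 is new even in the setting of [2], where $r=3$. The graphs of [2] contain induced 4-cycles and diamonds. In ours, for $g\ge4$, the triangles are edge-disjoint and are the only cycles of length at most $g$. In that setting our constant is 6. We do not lower the constant 4 of [2], and we do not settle Davies's question, recorded in [2], of whether 3 is possible.

**Theorem 2.** Let $F$ be a graph with an edge, and let $n\ge\chi(F)$ and $g\ge3$. There is a graph $G$ with $\chi(G)=n$ and $\omega(G)=\omega(F)$ such that:

1. every $F$-free induced subgraph of $G$ is $(2\chi(F)+1)$-colourable;
2. $G$ contains an induced copy of $F$, and every cycle of length at most $g$ lies in such a copy.

Take $g\ge|V(F)|$. Then $G$ has the same girth as $F$ if $F$ has a cycle, and the same odd girth if $F$ is not bipartite. This proves the girth conjecture of [5].

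Theorem 2 also determines the order of the least possible $c_F$:
$$\chi(F)-1\le c_F\le 2\chi(F)+1 .$$
For the lower bound, a host graph of chromatic number greater than $c_F$ must contain an induced $F$. It therefore contains the $F$-free graph $F-v$, for any vertex $v$ of $F$.

For a class $\mathcal C$, let $\chi_{\mathcal C}(m)=\sup\{\chi(G):G\in\mathcal C,\ \omega(G)=m\}$. By [1], every function $f$ with $f(1)=1$ and $f(m)\ge\binom{3m+1}3$ for $m\ge2$ equals $\chi_{\mathcal C}$ for some hereditary class. We make this threshold linear.

**Corollary 3.** Let $g\ge4$, and let $f:\mathbb N\to\mathbb N\cup\{\infty\}$ satisfy $f(1)=1$ and $f(m)\ge\max\{2m+1,6\}$ for $m\ge2$. There is a hereditary class $\mathcal C$ with $\chi_{\mathcal C}=f$ whose members are diamond-free and have no hole of length at most $g$.

With $f(m)=3^m$ for $m\ge 2$, this gives a $\chi$-bounded class of $\{C_4,\text{diamond}\}$-free graphs that is not polynomially $\chi$-bounded. This answers Problem 10.11 of Chudnovsky, Cook, Davies and Oum [3] in the negative. It also disproves Nguyen's conjecture that $\chi$-bounded classes of $C_4$-free graphs are linearly $\chi$-bounded (see [9, Conjecture 1.1]).

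### Method

The constructions in [1, 2, 5] join vertices of an oriented graph according to path lengths modulo a prime. Ours is random. We take $n$ stable layers of equal size. At stage $k$ we place random copies of $F$ on the first $k$ layers, and each stage is far sparser than the one before.

At the scale of stage $k-1$, an $F$-free set can be dense in at most $\chi(F)-1$ of the first $k-1$ layers. This lets us colour its layers greedily with $\chi(F)$ colours. The vertices at which this colouring fails form a very sparse set, which we colour separately.

The use of equal layers with widely separated densities, and of a dichotomy between dense and very sparse sets, follows Liu and Meng's disproof of the El-Zahar–Erdős conjecture [7]. Related multiscale random graphs appear in work of Janzer, Steiner and Sudakov [6] and of Kohlmeyer and Kruer (see [10]). Deleting short cycles goes back to Erdős [4]. Placing copies of a graph on the edges of a hypergraph of large girth goes back to Nešetřil and Rödl [8]. The proofs below do not rely on any of these results.

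## 2. Amalgams and thin sets

Throughout, $g\ge3$, and $\mathcal F$ is a finite family of graphs, each with at least one edge, such that $K_2\in\mathcal F$.

A *cycle of length $\ell\ge2$* in a family of sets consists of distinct sets $A_1,\dots,A_\ell$ and distinct elements $v_1,\dots,v_\ell$ with $v_i\in A_i\cap A_{i+1}$, where indices are taken modulo $\ell$.

An *$(\mathcal F,g)$-amalgam* is a graph $G$ together with a family of vertex subsets, called *cells*, such that:

* every cell induces a copy of a member of $\mathcal F$;
* every edge of $G$ lies in a cell;
* the family of cells has no cycle of length at most $g$.

In particular, two cells share at most one vertex, so each edge lies in exactly one cell.

**Lemma 4.** In an $(\mathcal F,g)$-amalgam $G$, every cycle of length at most $g$ lies in a cell. So does every clique with at least two vertices.

*Proof.* Let $C$ be a cycle of length at most $g$. The bipartite incidence graph between $V(C)$ and the cells is a forest, since a cycle in it would give a cycle of at most $g$ cells.

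Suppose that consecutive edges $uv,vw$ of $C$ lie in different cells $A,A'$. The path $C-v$ gives a walk from $A$ to $A'$ in this forest that avoids $v$. But $v$ is adjacent to both $A$ and $A'$ in the forest, a contradiction. So all edges of $C$ lie in one cell.

Given a clique, fix one of its edges $uv$. Every triangle $uvw$ lies in a cell, which must be the unique cell containing $uv$. ∎

For $Y\subseteq V(G)$, define
$$\operatorname{ex}(Y)=\sum_{\text{cells }A}(|A\cap Y|-1)^+,$$
where $x^+=\max\{x,0\}$. Call $Z\subseteq V(G)$ *thin* if $\operatorname{ex}(Y)<\frac76|Y|$ for every nonempty $Y\subseteq Z$.

**Lemma 5.** Let $Z$ be thin and let $c\ge3$. Suppose that for every cell $A$, the graph $G[A\cap Z]$ is either $(c-1)$-colourable or complete with at most $c$ vertices. Then $G[Z]$ is $c$-colourable.

*Proof.* Suppose not, and choose a minimal $W\subseteq Z$ such that $G[W]$ is not $c$-colourable. Then $G[W]$ has minimum degree at least $c\ge3$. A *piece* is a set $A\cap W$ of size at least 2, where $A$ is a cell. Let $Y$ be the set of vertices that lie in at least two pieces.

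We claim that every piece $P\not\subseteq Y$ has $|P\cap Y|\ge3$. Suppose instead that $S=P\cap Y$ has at most two vertices. By minimality, $G[W\setminus(P\setminus S)]$ has a $c$-colouring. Vertices of $P\setminus S$ have no neighbours in $W\setminus P$. So we obtain a contradiction if the colouring of $S$ extends to $G[P]$.

This is immediate if $G[P]$ is complete with at most $c$ vertices. Otherwise $G[P]$ is $(c-1)$-colourable, and there are two cases.

* If $S$ uses at most one colour, colour $P\setminus S$ with $c-1$ colours not used on $S$.
* If $S=\{u,v\}$, where $u$ has colour $a$ and $v$ has colour $b\ne a$, colour $P\setminus\{v\}$ with the $c-1$ colours other than $b$. Permute these colours so that $u$ gets $a$.

This proves the claim. Consequently every piece $P$ has $|P\cap Y|\ge2$, and $|P\cap Y|\ge3$ whenever $|P|\ge3$. In particular $Y\neq\emptyset$, and
$$\operatorname{ex}(Y)=\sum_P(|P\cap Y|-1)=\sum_{v\in Y}\ \sum_{P\ni v}\Big(1-\frac1{|P\cap Y|}\Big).$$

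If $v$ lies in at least three pieces, its inner sum is at least $\frac32$. If $v$ lies in exactly two pieces, one of them has at least three vertices, because $v$ has degree at least 3 in $G[W]$. Its inner sum is then at least $\frac12+\frac23=\frac76$. Hence $\operatorname{ex}(Y)\ge\frac76|Y|$, contradicting thinness. ∎

## 3. The random construction

**Lemma 6.** For every $n\ge2$ there exist an integer $N\ge1$, positive reals $\delta_1,\dots,\delta_n$ with $\delta_n=1/n$, positive reals $\varepsilon_1\le\dots\le\varepsilon_n$, and an $(\mathcal F,g)$-amalgam $G$ as follows. The vertex set $V$ of $G$ is partitioned into stable sets $V_1,\dots,V_n$ of size $N$. Writing $U_k=V_1\cup\dots\cup V_k$, we have:

**(R1)** Let $k\in[n]$, $F\in\mathcal F$ and $X\subseteq V$. If $|X\cap V_i|\ge\delta_kN$ for at least $\chi(F)$ indices $i\le k$, then $X$ contains a cell inducing $F$.

**(R2)** Let $2\le k\le n$ and $B\subseteq V$. If $|B\cap V_i|\le\delta_{k-1}N$ for all $i$, then at most $\varepsilon_kN/n$ vertices of $V_k$ have a neighbour in $B$.

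**(R3)** Every $Z\subseteq V$ with $|Z\cap U_k|\le\varepsilon_kN$ for all $k\in[n]$ is thin.

*Proof.* **Parameters.** Let $q=\max_{F\in\mathcal F}|V(F)|\ge2$ and $p=|\mathcal F|n^q$. Start with $\delta_n=1/n$. For $k=n,n-1,\dots,1$ in turn, define
$$D_k=\lceil 2(n+1)\delta_k^{-q}\rceil,\qquad M_k=p\sum_{j=k}^nD_j,\qquad \varepsilon_k=(2^qnM_k)^{-14},$$
$$a_k=\frac{\varepsilon_k}{qn},\qquad \theta_k=\exp\Big(\frac{n+1}{a_k}\Big),\qquad \delta_{k-1}=\frac1{qM_k\theta_k}.$$
Then $\varepsilon_1\le\dots\le\varepsilon_n<1$. Since $2^qM_n\ge24$, we also have
$$e^2n\,\varepsilon_n^{1/12}\le e^2n\,\varepsilon_n^{1/14}\le e^2/24<\tfrac12. \tag{1}$$
None of these constants depends on $N$. We let $N\to\infty$, and write "whp" for "with probability tending to 1".

**Trials.** Take disjoint sets $V_1,\dots,V_n$ of size $N$. A *$k$-pattern* is a pair $(F,\varphi)$, where $F\in\mathcal F$ and $\varphi:V(F)\to[k]$ is a proper colouring, not necessarily surjective. For each $k\le n$ there are at most $p$ such patterns.

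For each $k\in[n]$ and each $k$-pattern $(F,\varphi)$, perform $D_kN$ *trials of stage $k$*. Such a trial is a random map $\psi:V(F)\to V$, with $\psi(x)$ uniform in $V_{\varphi(x)}$. All choices, over all vertices $x$ and all trials, are independent.

A trial of stage $k$ has its image in $U_k$. There are at most $M_kN$ trials of stage at least $k$. We show that each of the following four statements holds whp.

**(a)** *For every $k$, every $k$-pattern $(F,\varphi)$, and every $X$ with $|X\cap V_i|\ge\delta_kN$ for all $i\in\varphi(V(F))$, more than $N$ of the stage-$k$ trials of this pattern have their image in $X$.*

Fix $k$, the pattern and $X$, and let $T$ count these trials. Each of the $D_kN$ trials is counted with probability at least $\delta_k^q$. As $1-e^{-1}>\frac12$,
$$\mathbb E\,e^{-T}\le\exp(-\tfrac12\delta_k^qD_kN)\le e^{-(n+1)N}.$$
By Markov's inequality, $\Pr(T\le N)\le e^{-nN}$. There are at most $np\,2^{nN}$ choices of $k$, the pattern and $X$, so (a) holds whp.

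**(b)** *For every $k\ge2$ and every $B$ with $|B\cap V_i|\le\delta_{k-1}N$ for all $i$, fewer than $a_kN$ trials of stage at least $k$ have an image meeting $B$.*

Fix $k$ and $B$, and let $T$ count these trials. Each trial meets $B$ with probability at most $q\delta_{k-1}$, so
$$\mathbb E\,\theta_k^T\le(1+\theta_kq\delta_{k-1})^{M_kN}\le e^N.$$
Thus $\Pr(T\ge a_kN)\le e^N\theta_k^{-a_kN}=e^{-nN}$. There are at most $n2^{nN}$ choices of $k$ and $B$, so (b) holds whp.

Call $Y\subseteq V$ *small* if $|Y\cap U_k|\le\varepsilon_kN$ for every $k$. For a trial $\psi$, let $t_Y(\psi)=|\psi^{-1}(Y)|$. Let $S_Y=\sum_\psi(t_Y(\psi)-1)^+$, where the sum is over all trials.

**(c)** *Every nonempty small set $Y$ satisfies $S_Y<\frac76|Y|$.*

Fix such a set $Y$, and put
$$y=|Y|,\qquad \rho=y/N\le\varepsilon_n,\qquad \lambda=\rho^{-13/14}>1,\qquad \rho_k=|Y\cap U_k|/N.$$
Since $\rho_k\le\min\{\rho,\varepsilon_k\}$, we have $\rho_k\le\rho^{13/14}\varepsilon_k^{1/14}$. Hence $\lambda\rho_k\le\varepsilon_k^{1/14}<1$.

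In a trial $\psi$ of stage $k$, each vertex lands in $Y$ independently with probability at most $\rho_k$. Therefore
$$\mathbb E\,\lambda^{(t_Y(\psi)-1)^+}\le1+\sum_{s=2}^q\binom qs\rho_k(\lambda\rho_k)^{s-1}\le1+2^q\rho\,\varepsilon_k^{1/14}=1+\frac{\rho}{nM_k}.$$
Stage $k$ has at most $M_kN$ trials. Multiplying over all trials of all $n$ stages gives $\mathbb E\,\lambda^{S_Y}\le e^{\rho N}=e^y$. Hence
$$\Pr(S_Y\ge\tfrac76y)\le e^y\lambda^{-7y/6}=e^y\rho^{13y/12}.$$

There are at most $\binom{nN}y\le(en/\rho)^y$ sets of size $y$. So (c) fails with probability at most
$$\sum_{1\le y\le\varepsilon_nN}\big(e^2n\,(y/N)^{1/12}\big)^y.$$
By (1), the $y$th term is at most $2^{-y}$. For fixed $y$ it tends to 0 as $N\to\infty$. By dominated convergence the sum tends to 0.

For $1\le\ell\le g$, an *$\ell$-collision* consists of distinct trials $\psi_1,\dots,\psi_\ell$ and, for each $i$, distinct vertices $x_i,y_i$ in the domain of $\psi_i$, such that $\psi_i(y_i)=\psi_{i+1}(x_{i+1})$ for all $i$ modulo $\ell$. A 1-collision records that a trial is not injective.

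**(d)** *There are at most $N$ collisions.*

The $\ell$ equalities involve disjoint pairs of independent random variables, so they all hold with probability at most $N^{-\ell}$. The expected number of collisions is therefore at most $\sum_{\ell=1}^g(M_1q^2)^\ell$. This does not depend on $N$, so (d) holds whp by Markov's inequality.

**The graph.** Fix $N$ and an outcome satisfying (a)–(d). Discard one trial from each collision, which discards at most $N$ trials in total. For each surviving trial $\psi$ with pattern $(F,\varphi)$, declare its image a cell, and add the edge $\psi(x)\psi(x')$ for every $xx'\in E(F)$. Let $G$ be the resulting graph on $V$.

No collision survives. So the surviving trials are injective, the images of any two share at most one vertex, and the cells form no cycle of length at most $g$. In particular, no trial adds an edge inside the image of another, so each cell induces a copy of its graph $F$. Thus $G$ is an $(\mathcal F,g)$-amalgam. Each $V_i$ is stable because the colourings $\varphi$ are proper.

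For (R1), colour $F$ properly using $\chi(F)$ of the given indices. By (a), some trial of this pattern with image in $X$ survives.

For (R2), a vertex of $V_k$ with a neighbour in $B$ lies in the image of a trial that meets both $V_k$ and $B$. This trial has stage at least $k$. By (b), there are at most $qa_kN=\varepsilon_kN/n$ such vertices.

For (R3), every nonempty $Y\subseteq Z$ is small, so $\operatorname{ex}(Y)\le S_Y<\frac76|Y|$ by (c). ∎

## 4. Colouring the $F$-free induced subgraphs

**Proposition 7.** The amalgam $G$ of Lemma 6 has the following properties.

1. $\chi(G)=n$, and $G$ contains an induced copy of every $F\in\mathcal F$ with $\chi(F)\le n$.
2. If $F\in\mathcal F$ and $G[X]$ is $F$-free, then there is a thin set $Z\subseteq X$ with $\chi(G[X\setminus Z])\le\chi(F)$.

*Proof.* **Part 1.** The layers are stable, so $\chi(G)\le n$. In any assignment of $n-1$ colours, each layer has a colour that appears on at least $N/n$ of its vertices. Some colour does so in two layers. Applying (R1) with $k=n$ and $F=K_2$ to this colour class gives a monochromatic edge. So $\chi(G)=n$. The second assertion is (R1) with $k=n$ and $X=V$.

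**Part 2.** Let $t=\chi(F)$ and $X_i=X\cap V_i$. Put $L_1=B_1=\emptyset$, and for $2\le k\le n$ define
$$L_k=\{i<k:|X_i|\ge\delta_{k-1}N\},\qquad B_k=\bigcup_{i<k,\ i\notin L_k}X_i .$$
Since $G[X]$ is $F$-free, (R1) applied with $k-1$ gives $|L_k|\le t-1$. We can therefore choose $\gamma(1),\dots,\gamma(n)\in[t]$ in order so that
$$\gamma(k)\ne\gamma(i)\quad\text{for all } i\in L_k .$$

Let $Z_k$ be the set of vertices of $X_k$ with a neighbour in $B_k$, and let $Z=Z_1\cup\dots\cup Z_n$. We have $Z_1=\emptyset$, and (R2) gives $|Z_k|\le\varepsilon_kN/n$ for $k\ge2$. Hence for every $k$,
$$|Z\cap U_k|\le\sum_{j\le k}\varepsilon_jN/n\le\varepsilon_kN.$$
By (R3), $Z$ is thin.

Give every vertex of $X_k\setminus Z$ the colour $\gamma(k)$. Consider an edge $uv$ of $G[X\setminus Z]$, with $u\in X_i$, $v\in X_k$ and $i<k$. Since $v\notin Z_k$, we have $u\notin B_k$. Thus $i\in L_k$, and so $\gamma(i)\ne\gamma(k)$. The colouring is proper. ∎

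**Proof of Theorem 1.** Apply Proposition 7 with $\mathcal F=\{K_2,\dots,K_r\}$. Then $\chi(G)=n$ and $G$ contains $K_r$. Lemma 4 gives $\omega(G)=r$ and part 2.

Let $H=G[X]$ have clique number $m<r$. We may assume $m\ge2$. Since $H$ is $K_{m+1}$-free and $K_{m+1}\in\mathcal F$, there is a thin $Z\subseteq X$ with $\chi(G[X\setminus Z])\le m+1$. Every cell meets $Z$ in a clique with at most $m$ vertices, so Lemma 5 gives $\chi(G[Z])\le\max\{m,3\}$. Therefore
$$\chi(H)\le m+1+\max\{m,3\}=\max\{2m+1,6\}.\qquad∎$$

**Proof of Theorem 2.** Apply Proposition 7 with $\mathcal F=\{K_2,F\}$. Then $\chi(G)=n$ and $G$ contains an induced $F$. Lemma 4 gives $\omega(G)=\omega(F)$ and part 2.

Let $G[X]$ be $F$-free, and take $Z$ as in Proposition 7. Every cell induces a $\chi(F)$-colourable graph, so Lemma 5 applies with $c=\chi(F)+1\ge3$. Therefore
$$\chi(G[X])\le\chi(G[X\setminus Z])+\chi(G[Z])\le2\chi(F)+1.\qquad∎$$

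**Proof of Corollary 3.** We argue as in [1]. Let $G_{r,n}$ be the graph of Theorem 1. Let $\mathcal C$ consist of all induced subgraphs of the graphs $G_{r,n}$, over all integers $r\ge2$ and $r\le n\le f(r)$. Clearly $\chi_{\mathcal C}(1)=1$, and the graphs $G_{m,n}$ show that $\chi_{\mathcal C}(m)\ge f(m)$ for $m\ge2$.

Conversely, let $H$ be an induced subgraph of one of these graphs $G_{r,n}$, with $\omega(H)=m\ge2$. If $m=r$, then $\chi(H)\le n\le f(m)$. If $m<r$, then $\chi(H)\le\max\{2m+1,6\}\le f(m)$. Finally, part 2 of Theorem 1 excludes induced diamonds and holes of length at most $g$. ∎

## 5. Infinite families

Because the bound in Theorem 2 does not depend on $|V(F)|$, the method also handles infinite families. Following [5], call a family of finite graphs *durable* if there is an infinite graph of infinite chromatic number in which every induced subgraph of infinite chromatic number contains all members of the family as induced subgraphs. It is shown in [5] that finite families and the family of paths are durable.

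**Corollary 8.** Every family of graphs of bounded chromatic number is durable. In particular, the family of all forests and the family of all bipartite graphs are durable.

*Proof.* List the members up to isomorphism as $F_1,F_2,\dots$. By adding a disjoint edge to each, we may assume that they all have an edge. Let $t\ge2$ bound their chromatic numbers. For $n\ge2$, let $G_n$ be given by Proposition 7 for $\{K_2,F_1,\dots,F_n\}$, with $\chi(G_n)=n$. The disjoint union of the graphs $G_n$ has infinite chromatic number.

Let $H$ be an $F_i$-free induced subgraph of this union. For $n\ge i$, Proposition 7 and Lemma 5 with $c=t+1$ show that the part of $H$ in $G_n$ is $(2t+1)$-colourable. For $n<i$ that part is $n$-colourable. So $\chi(H)\le\max\{2t+1,i\}$, which is finite. ∎
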